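\documentclass{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\B}{{\cal B}}
\newcommand{\I}{{\cal I}}
\newcommand{\LL}{{\cal L}}
\newcommand{\hgt}{\mathrm{ht}}
\newcommand{\Inf}{\mathrm{Inf}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}{Observation}

\title{Near-Logarithmic Hardness of Maximum Independent Set\\
for Boxes in Three Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that, for every $\eps>0$, maximum independent set for $n$
axis-aligned boxes in three dimensions cannot be approximated within a
factor $(\log n)^{1-\eps}$ in polynomial time, unless NP has randomized
quasipolynomial-time algorithms. Mitchell's constant-factor algorithm for
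rectangles yields the factor $O(\log n)$, so the exponent is optimal. The
lower bound holds even if no point lies in three of the boxes. The proof
arranges the boxes in nearly $\log n$ levels, and uses tests derived from
2-to-1 games to make it hard to decide whether different levels can be used
together.
\end{abstract}

\section{Introduction}

In the {\em maximum independent set of boxes} (MISB) problem, the input is a
set $\B$ of $n$ axis-aligned boxes in $\mathbb{R}^3$, and the task is to
select as many pairwise disjoint boxes as possible. We write $\alpha(\B)$ for
the optimum.

In general graphs, independent set is NP-hard to approximate within
$n^{1-\eps}$~\cite{Zuckerman}. Geometry often helps a great deal. Fat objects,
such as cubes, admit a polynomial-time approximation scheme in every fixed
dimension~\cite{EJS}. Rectangles in the plane, with no restriction on their
shapes, admit a quasipolynomial-time approximation scheme~\cite{AHW}. In
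polynomial time, the factor for rectangles fell from $O(\log n)$~\cite{AKS} to
$O(\log\log n)$~\cite{CC09}, and then to a constant in the work of
Mitchell~\cite{Mitchell}. The constant has since been lowered to
$2+\eps$~\cite{Galvez,GRR}.

For boxes in $\mathbb{R}^3$, the standard algorithms reduce to the plane by
divide and conquer~\cite{BDMR,CC09}. Choose a horizontal plane with at most
half of the boxes entirely on either side. The boxes that it crosses form a
planar instance. Recursing on both sides splits $\B$ into $O(\log n)$ levels,
each a union of planar instances that do not interact. Applying Mitchell's
algorithm to every level, and keeping only the best level, gives an
$O(\log n)$-approximation.

In the plane, Mitchell's theorem removed a logarithmic loss of exactly this
kind, and it is natural to ask whether the remaining one can be removed too.
The strongest published hardness result that we know of is due to Chleb\'{\i}k
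and Chleb\'{\i}kov\'a~\cite{Chlebik}, who rule out factors below $245/244$.
On the extremal side, Tomon showed that the ratio of the piercing number to
the independence number can be $\Omega(\log\alpha/\log\log\alpha)$
in $\mathbb{R}^3$~\cite{Tomon23}, and recently that there are triangle-free
families of $n$ boxes with $\alpha=O(n\log\log n/\log n)$~\cite{Tomon26}.
Such examples do not by themselves exclude good algorithms.

\subsection*{Our Contribution}

We prove that keeping a single level is essentially the best one can do. For
every $\eps>0$, MISB has no polynomial-time $(\log n)^{1-\eps}$-approximation,
unless NP has randomized quasipolynomial-time algorithms
(Theorem~\ref{thm:main}). Under this assumption, the best exponent of $\log n$
in the approximation factor is therefore exactly $1$. The hard instances are
unweighted and their intersection graphs are triangle-free. For weighted boxes
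the reduction is deterministic.

The proof has two parts. (1) We build $m$ levels of boxes, each box carrying
a string of $m$ digits, so that intersecting boxes carry strings that differ
in exactly one digit. The permitted changes of a digit are prescribed by a
system of {\em tests}. A coloring of the digits that respects many tests
gives, by parity, an independent set that uses all levels at once.
Conversely, if no set of digits can tell the two sides of the tests apart,
then using one level depletes a resource that all later levels need. (2) We
show that these two kinds of test systems are hard to tell apart. The
important point is to reach error $1/m$ with digits whose length grows only
logarithmically in $m$, so that $\log n$ is nearly linear in $m$.

Several ingredients have earlier sources. It was Tomon's
theorem~\cite{Tomon26} that led us to consider triangle-free families, and we
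claim no priority for our arrangement of boxes as an extremal construction.
Using one coordinate to encode a game tree is an idea from the study of
Burling's graphs~\cite{Burling,KW}. The other two coordinates use the
rectangle model of max point-tolerance graphs~\cite{MPT}. Our basic test
adapts the subcube test of Bansal and Khot~\cite{BK}, and its analysis is a
variant of the ``It Ain't Over Till It's Over'' theorem~\cite{MOO}. We
amplify it by the vector-valued method of Dinur and Steurer~\cite{DS}. The
only deep result that we use without proof is the 2-to-1 Games Theorem.

\section{Preliminaries}

Boxes are closed and axis-aligned. We construct boxes with integer
coordinates, some of which are degenerate. Enlarging each by $1/3$ in every
direction keeps disjoint boxes disjoint and gives intersecting boxes a common
interior point. Thus it does not matter whether ``independent'' means
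disjoint or interior-disjoint.

Logarithms are binary, $[k]=\{1,\ldots,k\}$, and $x_+=\max\{x,0\}$.
Expectations over finite sets are uniform. For a nonempty finite set $S$, we
write $S[g]$ for the average of a function $g$ over $S$, and
$S[A]=|A\cap S|/|S|$ for the density of a set $A$ in $S$.

\medskip
\noindent{\bf Pointed intervals.}\quad
To integers $a^-\le a\le a^+$ we associate the rectangle
$[a^-,a]\times[a,a^+]$, which has a corner on the diagonal.

\begin{observation}\label{obs:pointed}
The rectangles of $(a^-,a,a^+)$ and $(c^-,c,c^+)$ intersect if and only if
$c\in[a^-,a^+]$ and $a\in[c^-,c^+]$.
\end{observation}

\begin{proof}
The first projections meet if and only if $a^-\le c$ and $c^-\le a$. The
second projections meet if and only if $c\le a^+$ and $a\le c^+$.
\end{proof}

\medskip
\noindent{\bf Test systems.}\quad
A {\em test} on a finite set $V$ is a pair $(S,T)$ of disjoint nonempty
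subsets of $V$, its {\em sources} and its {\em targets}. A {\em test system}
$(V,\LL)$ is a nonempty list $\LL$ of tests on $V$, repetitions allowed, such
that
\begin{itemize}
\item all source sets have the same size;
\item all target sets have the same size, and this size divides $|V|$;
\item a random target of a random test is uniformly distributed on $V$.
\end{itemize}
A coloring $f:V\to\{\pm1\}$ {\em splits} the test $(S,T)$ if $f$ takes one
value on all of $S$ and the other value on all of $T$.

\medskip
\noindent{\bf 2-to-1 games.}\quad
A {\em 2-to-1 game} consists of a bipartite multigraph $(U,W,E)$ and, for each
edge $e$, a map $\pi_e:[2r]\to[r]$ under which every element has exactly two
preimages. A labeling $\ell$ assigns elements of $[r]$ to $U$ and elements of
$[2r]$ to $W$. It {\em satisfies} $e=(u,w)$ if $\pi_e(\ell(w))=\ell(u)$. The
{\em value} of the game is the largest fraction of edges satisfied by a
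labeling.

\begin{theorem}[2-to-1 Games Theorem~\cite{KMS17,DKKMSa,DKKMSb,BKS,KMS23}]
\label{thm:games}
For every $\zeta>0$ there is an $r$ for which it is NP-hard to distinguish
2-to-1 games of value at least $1-\zeta$ from those of value at most $\zeta$.
\end{theorem}

We use two routine normalizations. First, $r$ can be made divisible by any
prescribed constant $c$: take the product of both alphabets with $[c]$, and
let each map act as the identity on the new coordinate. The value is
unchanged.

Second, all vertices can be given the same degree. Replace each vertex by as
many copies as its degree. Replace each edge $(u,w)$ by edges of weight
$1/(\deg u\cdot\deg w)$, carrying the same map, between all copies of $u$ and
all copies of $w$. Every copy now has weighted degree $1$, and choosing a
random copy of each vertex shows that the value is unchanged. Multiply the
weights by an integer $M$ and round each up or down so that all degrees remain
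$M$, which is possible by integrality of flows. There are at most $|E|^3$
weighted edges, of total weight $M|E|$, so the value changes by at most
$|E|^2/M$. A polynomially large $M$ makes this negligible.

\medskip
\noindent{\bf Fourier analysis.}\quad
A function $h:\{\pm1\}^\Gamma\to\mathbb{R}$ has an expansion
$h(x)=\sum_{\beta\subseteq\Gamma}\hat h(\beta)\prod_{i\in\beta}x_i$. Norms of
such functions refer to the uniform probability measure. We use the
hypercontractive inequalities (see~\cite[Chapters 9 and 10]{ODonnell}): for
$p\ge2$ and $0\le\rho\le1$,
\begin{equation}\label{eq:hyper}
\|h\|_p^2\le\sum_\beta (p-1)^{|\beta|}\,\hat h(\beta)^2,
\qquad
\sum_\beta\rho^{|\beta|}\,\hat h(\beta)^2\le\|h\|_{1+\rho}^2 .
\end{equation}

\section{The Structure Theorem}

The structure theorem supplies the test systems on which the reduction runs.
We state it now, apply it in Section~\ref{sec:reduction}, and prove it in
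Section~\ref{sec:proof}.

\begin{theorem}\label{thm:structure}
For every $\delta\in(0,1/2]$ there is an integer $b\ge2$ with the following
property. Given a 3-CNF formula $\varphi$ of size $N\ge 2$ and a power of two
$t$, one can deterministically construct, in time $N^{O(t)}$, a test system
$(V,\LL)$ such that, with $m=b^t$:
\begin{description}
\item[(i)] if $\varphi$ is satisfiable, then some coloring of $V$ splits at
least an $m^{-\delta}$ fraction of the tests;
\item[(ii)] if $\varphi$ is unsatisfiable, then for every $A\subseteq V$,
\[
\E_{(S,T)\in\LL}\bigl(S[A]-2t\cdot T[A]\bigr)_+\le\frac1m .
\]
\end{description}
The constant in the running time depends only on $\delta$.
\end{theorem}

In case (i), one of the two color classes makes the expectation above at least
$m^{-\delta}/2$. In case (ii), every set is about as dense among the targets
of a test as among its sources, up to a factor $O(\log m)$ and a very small
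average error.

\section{The Reduction}\label{sec:reduction}

Fix a test system $(V,\LL)$ from Theorem~\ref{thm:structure}, with $m\ge16$.
Let $|S|$ and $|T|$ denote the common sizes of its source and target sets.
Put
\[
q=|V|/|T|,\qquad H=m^4,\qquad D=[H]\times V .
\]
The elements of $D$ are called {\em digits}, and the {\em height} of the digit
$d=(h,v)$ is $\hgt(d)=h$. We number the digits $0,\ldots,|D|-1$ in order of
nondecreasing height. A string $(d_1,\ldots,d_m)\in D^m$ is identified with
the integer $\sum_i d_i|D|^{i-1}$, so that $d_m$ is the most significant
digit.

\medskip
\noindent{\bf The tree.}\quad
We build a rooted tree in which {\em digit nodes} alternate with {\em test
nodes}. The root is the digit node of level $0$. For $j=1,\ldots,m$, each
digit node of level $j-1$ has $q$ children, which are test nodes of level $j$.
Each test node $\theta$ is labeled with a test $(S_\theta,T_\theta)$, drawn
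from $\LL$ uniformly and independently. It has $H|T|$ children, which are
digit nodes of level $j$, labeled by the digits in $[H]\times T_\theta$.

Since $qH|T|=|D|$, level $j$ has $|D|^j$ digit nodes and $M_j=q|D|^{j-1}$ test
nodes. The path from the root to a digit node of level $j$ determines test
nodes $\theta_1,\ldots,\theta_j$ and digits $d_1,\ldots,d_j$. We write
$\nu(\theta)$ for the parent of a test node $\theta$. Number the leaves from
left to right, and let $Y_\theta$ be the interval spanned by the numbers of
the leaves below $\theta$. Two such intervals meet if and only if their nodes
lie on a common path from the root.

\medskip
\noindent{\bf The boxes.}\quad
There is one {\em box of level $j$} for each triple $(\theta,s,\xi)$ in which
$\theta$ is a test node of level $j$, $s\in[H]\times S_\theta$, and
$\xi\in D^{m-j}$. Let $d_1,\ldots,d_{j-1}$ be the digits on the path to
$\nu(\theta)$, and define
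\begin{align*}
a^-&=(0,\ldots,0,\;s,\;\xi),\\
a&=(d_1,\ldots,d_{j-1},\;s,\;\xi),\\
a^+&=(|D|-1,\ldots,|D|-1,\;|D|-1,\;\xi).
\end{align*}
The box is $[a^-,a]\times[a,a^+]\times Y_\theta$, and we call $a$ its {\em
anchor}. Let $\B$ be the set of all these boxes. Every level has
$M_j\cdot H|S|\cdot|D|^{m-j}=qH|S||D|^{m-1}$ boxes. Thus, with $n=|\B|$, each
level has exactly $n/m$ boxes.

\begin{claim}\label{claim:meet}
Let $(\theta,s,\xi)$ and $(\theta',s',\xi')$ be distinct boxes, of levels
$i\le j$, with anchors $a$ and $c$. They intersect if and only if $i<j$, the
node $\theta$ is an ancestor of $\theta'$, $(c_{i+1},\ldots,c_m)=\xi$, and
$c_i>s$. In that case $a$ and $c$ differ exactly in digit $i$, where
$a_i\in[H]\times S_\theta$ and $c_i\in[H]\times T_\theta$.
\end{claim}

\begin{proof}
The third projections meet exactly when $\theta$ equals $\theta'$ or is an
ancestor of it, so assume this. Then the anchors agree in digits
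$1,\ldots,i-1$. We apply Observation~\ref{obs:pointed}. The condition
$c\in[a^-,a^+]$ says that $(c_{i+1},\ldots,c_m)=\xi$ and $c_i\ge s$.

If $i=j$, this condition and its counterpart $a\in[c^-,c^+]$ force the two
triples to be equal. If $i<j$, then $c_i\in[H]\times T_\theta$, so
$c_i\ne s$. Moreover $c\in[a^-,a^+]$ implies that the anchors agree in digits
$j,\ldots,m$, which gives $a\in[c^-,c^+]$.
\end{proof}

\begin{claim}\label{claim:triangle}
No three boxes of $\B$ intersect pairwise.
\end{claim}

\begin{proof}
Their levels would be $i<j<l$. The second and third anchors would each differ
from the first only in digit $i$, yet would differ from each other in digit
$j$.
\end{proof}

\medskip
\noindent{\bf Satisfiable formulas.}\quad
A coloring of $V$ gives a coloring of the boxes by parity.

\begin{claim}\label{claim:yes}
If $\varphi$ is satisfiable, then $\alpha(\B)\ge n/(4m^\delta)$ with
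probability at least $1-me^{-m^2}$.
\end{claim}

\begin{proof}
Let $f$ be the coloring of Theorem~\ref{thm:structure}(i). Call a test node,
and each of its boxes, {\em good} if $f$ splits its test. For $j\ge2$ we have
$M_j\ge H=m^4$. By Hoeffding's inequality, except with probability
$e^{-2M_j/m^2}\le e^{-m^2}$, at least an $m^{-\delta}-1/m$ fraction of the
test nodes of level $j$ are good. If this holds for all $j\ge2$, there are at
least $(1-1/m)(m^{-\delta}-1/m)\,n\ge n/(2m^\delta)$ good boxes.

Give the box with anchor $((h_1,v_1),\ldots,(h_m,v_m))$ the sign
$\prod_i f(v_i)$. By Claim~\ref{claim:meet}, two intersecting good boxes have
opposite signs. The good boxes with the more common sign form the required
independent set.
\end{proof}

\medskip
\noindent{\bf Fair trees.}\quad
For unsatisfiable formulas, we first show that choices made at levels below
$j$ have too little freedom to adapt to the random tests of level $j$.

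Fix $j\in[m]$. A {\em threshold table} $\eta$ assigns a number
$\eta(\theta;d_{i+1},\ldots,d_{j-1};v)\in[H]$ to each test node $\theta$ of
each level $i<j$, each string in $D^{j-1-i}$, and each $v\in V$. For a digit
node $\nu$ of level $j-1$, whose path has test nodes
$\theta_1,\ldots,\theta_{j-1}$ and digits $d_1,\ldots,d_{j-1}$, put
\[
A_\nu=\bigl\{v\in V:\ \hgt(d_i)\le\eta(\theta_i;d_{i+1},\ldots,d_{j-1};v)
\text{ for all } i<j\bigr\}.
\]
We call the family $(A_\nu)_\nu$ a {\em pattern for level $j$}. The tree is
{\em fair} if, for every $j$ and every pattern for level $j$,
\begin{align}
\E_\theta\bigl(S_\theta[A_{\nu(\theta)}]
   -2t\cdot T_\theta[A_{\nu(\theta)}]\bigr)_+&\le\frac2m,\label{eq:F1}\\
\E_\theta\,T_\theta[A_{\nu(\theta)}]&\le\E_\nu V[A_\nu]+\frac1m.\label{eq:F2}
\end{align}
Here $\theta$ ranges over the test nodes of level $j$, and $\nu$ over the
digit nodes of level $j-1$.

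\begin{claim}\label{claim:fair}
If $\varphi$ is unsatisfiable, then the tree is fair with probability at least
$1-2me^{-m^2}$.
\end{claim}

\begin{proof}
For $j=1$ the only pattern is $A_\nu=V$, and both inequalities hold. Let
$j\ge2$, and condition on the labels of all lower levels. This fixes the set
of patterns. A threshold table has
\[
\sum_{i<j}M_i\,|D|^{j-1-i}\,|V|=(j-1)\,M_j/H
\]
entries. Hence the number of patterns is at most
$H^{mM_j/H}=\exp(4M_j\ln m/m^3)\le\exp(M_j/m^2)$.

For a fixed pattern, the left side of each inequality is an average of $M_j$
independent random variables with values in $[0,1]$. In~\eqref{eq:F1} its
expectation is at most $1/m$, by Theorem~\ref{thm:structure}(ii).
In~\eqref{eq:F2} its expectation is $\E_\nu V[A_\nu]$, because a random target
of a random test is uniform. By Hoeffding's inequality, each inequality fails
with probability at most $\exp(-2M_j/m^2)$. Since $M_j\ge m^4$, a union bound
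over patterns and levels proves the claim.
\end{proof}

\medskip
\noindent{\bf Charging scheme.}\quad
We charge the boxes chosen at each level to the positions that they make
unavailable to later levels.

\begin{claim}\label{claim:no}
If the tree is fair, then $\alpha(\B)\le(4t+3)\,n/m$.
\end{claim}

\begin{proof}
Let $\I\subseteq\B$ be independent, and let $F_j$ be the fraction of the boxes
of level $j$ that belong to $\I$. We show that $\sum_jF_j\le4t+3$. Let
$\eta(\theta,\xi)$ be the least height of a digit $s$ with
$(\theta,s,\xi)\in\I$, or $H$ if there is no such digit.

A {\em cell of level $j$} is a pair $(\nu,\xi)$, where $\nu$ is a digit node
of level $j$ and $\xi=(d_{j+1},\ldots,d_m)\in D^{m-j}$. Let
$\theta_1,\ldots,\theta_j$ and $d_1,\ldots,d_j$ be the test nodes and digits
on the path to $\nu$. The cell is {\em free} if
\[
\hgt(d_i)\le\eta\bigl(\theta_i,(d_{i+1},\ldots,d_m)\bigr)
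\qquad\text{for all } i\le j .
\]
Let $\mu_j$ be the fraction of cells of level $j$ that are free. Then
$\mu_0=1$.

Fix $j\in[m]$. For a digit node $\nu$ of level $j-1$, a height $h$, and
$\xi\in D^{m-j}$, define
\[
A_\nu^{h,\xi}=\bigl\{v\in V:\ \text{the cell }(\nu,((h,v),\xi))
\text{ is free}\bigr\}.
\]
For each fixed $(h,\xi)$, these sets form a pattern for level $j$. Below,
$\theta$ ranges over the test nodes of level $j$, $h$ over $[H]$, and $\xi$
over $D^{m-j}$, and we abbreviate $A=A_{\nu(\theta)}^{h,\xi}$. Put
\[
\Lambda_j=\E_{\theta,h,\xi}\ \mathbf{1}[h>\eta(\theta,\xi)]\cdot T_\theta[A].
\]

First we bound $F_j$. If $(\theta,(h,v),\xi)\in\I$, then $v\in A$. Indeed,
otherwise the definition of a free cell fails for some $i<j$. This gives a box
of $\I$ of level $i$ that intersects ours, by Claim~\ref{claim:meet}. Also, no
box of $\I$ has $h<\eta(\theta,\xi)$, and the boxes with $h=\eta(\theta,\xi)$
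form a $1/H$ fraction of the level. Using~\eqref{eq:F1} for each $(h,\xi)$, we
get
\[
F_j\le\frac1H+\E_{\theta,h,\xi}\ \mathbf{1}[h>\eta(\theta,\xi)]\cdot S_\theta[A]
\le\frac1H+\frac2m+2t\,\Lambda_j .
\]

Next we bound $\Lambda_j$. A cell of level $j$ is specified by $\theta$, a
digit $(h,v)\in[H]\times T_\theta$, and $\xi$. It is free if and only if
$v\in A$ and $h\le\eta(\theta,\xi)$. Using~\eqref{eq:F2} for each $(h,\xi)$,
we get
\[
\mu_j+\Lambda_j=\E_{\theta,h,\xi}T_\theta[A]\le\mu_{j-1}+\frac1m .
\]
Summing over $j$ gives $\sum_j\Lambda_j\le2$. Therefore
$\sum_jF_j\le m/H+2+4t\le4t+3$.
\end{proof}

It remains to choose the parameters.

\begin{theorem}\label{thm:main}
For every $\eps\in(0,1)$ there is a randomized algorithm that, given a 3-CNF
formula $\varphi$ of sufficiently large size $N$, runs in time
$2^{(\log N)^{O(1)}}$ and outputs a set $\B$ of $n$ axis-aligned boxes in
$\mathbb{R}^3$, no three of which intersect pairwise. With probability at
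least $0.99$,
\[
\alpha(\B)\ge\frac{n}{(\log n)^{\eps}}\ \text{ if $\varphi$ is satisfiable,}
\qquad
\alpha(\B)\le\frac{n}{(\log n)^{1-\eps}}\ \text{ if it is not.}
\]
Consequently, unless $\mathrm{NP}\subseteq
\mathrm{BPTIME}\bigl(2^{(\log N)^{O(1)}}\bigr)$, there is no $\eps>0$ for
which MISB has a polynomial-time, or even quasipolynomial-time,
$(\log n)^{1-\eps}$-approximation algorithm.
\end{theorem}

\begin{proof}
Take $\delta=\eps/3$, and let $t$ be the least power of two with
$m=b^t\ge(\log N)^{1/\delta}$. For large $N$ we have
$16\le m\le(\log N)^{2/\delta}$. Since $H^m\le n\le m|V||D|^m$ and
$|D|=N^{O(t)}$, we get
\[
m\le\log n=O(m\,t\log N)=O(m^{1+\delta}\log m).
\]
Thus $\log n\le m^{1+2\delta}$ for large $N$, and the construction takes
quasipolynomial time. Triangles are excluded by Claim~\ref{claim:triangle}.

If $\varphi$ is satisfiable, Claim~\ref{claim:yes} gives
$\alpha(\B)\ge n/(4m^\delta)\ge n/(\log n)^{3\delta}$. Otherwise,
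Claims~\ref{claim:fair} and~\ref{claim:no} give
\[
\alpha(\B)\le\frac{(4t+3)\,n}{m}\le\frac{n}{m^{1-\delta}}
\le\frac{n}{(\log n)^{(1-\delta)/(1+2\delta)}}
\le\frac{n}{(\log n)^{1-3\delta}} .
\]
In both cases the failure probability is at most $2me^{-m^2}<0.01$.

For the last assertion, run the reduction with $\eps/3$ in place of $\eps$.
The two bounds on $\alpha(\B)$ then differ by the factor
$(\log n)^{1-2\eps/3}$, so a $(\log n)^{1-\eps}$-approximation tells the cases
apart.
\end{proof}

\noindent{\em Remark.} Randomness is used only to give all levels the same
number of boxes. For weighted boxes, take $q=|\LL|$ instead, and label the
children of every digit node with the entire list $\LL$. Give each level total
weight $1$, shared equally among its boxes. If $\varphi$ is satisfiable, the
argument of Claim~\ref{claim:yes} gives an independent set of weight at least
$m^{1-\delta}/2$. If it is not, then \eqref{eq:F1} and~\eqref{eq:F2} hold for
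all families $(A_\nu)_\nu$, and the proof of Claim~\ref{claim:no} bounds the
weight of an independent set by $\sum_jF_j\le4t+3$. We still have
$\log n=O(mt\log N)$. So a polynomial-time $(\log n)^{1-\eps}$-approximation
for the weighted problem puts NP in {\em deterministic} quasipolynomial time.
Here too the exponent is optimal, since the planar algorithm of Chalermsook
and Walczak~\cite{CW} yields the factor $O(\log n\log\log n)$.

\section{Proof of the Structure Theorem}\label{sec:proof}

We first build a test system with constant parameters from a 2-to-1 game, and
then take a product of $t$ copies of it.

Let $p$ be a multiple of $20$ with $p\ge50/\delta$. Let $\rho$ be the
reciprocal of an integer, small enough that
\begin{equation}\label{eq:rho}
p^2\rho\le1,\qquad \rho\le36^{-2},\qquad \rho^{-4p\rho}\le2 .
\end{equation}
Put
\[
k=\rho^{-1-p/4},\qquad \zeta=\frac1{4k^2},\qquad b=\rho^{-p/10}.
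\]
Apply Theorem~\ref{thm:games} to turn $\varphi$ into a game $(U,W,E)$ whose
value is at least $1-\zeta$ if $\varphi$ is satisfiable, and at most $\zeta$
otherwise. We assume that all degrees are equal and that $\rho^4r$ is an
integer.

Let $\Gamma=[r]\times\{1,2\}$. For each edge $e$, fix a bijection
$\sigma_e:[2r]\to\Gamma$ whose first coordinate is $\pi_e$. For
$x\in\{\pm1\}^\Gamma$, let $x\circ\sigma_e\in\{\pm1\}^{2r}$ be the vector with
entries $(x\circ\sigma_e)_a=x_{\sigma_e(a)}$.

\medskip
\noindent{\bf The basic tests.}\quad
The ground set is $V_0=[k]\times W\times\{\pm1\}^{2r}$. We call a pair
$(i,w)\in[k]\times W$ a {\em table}. There is one {\em basic test} $\tau$ for
each choice of
\begin{itemize}
\item a vertex $u\in U$ and a sequence of edges $e_i=(u,w_i)$, $i\in[k]$,
repetitions allowed;
\item a set $J\subseteq[r]$ with $|J|=\rho^4r$;
\item a vector $x\in\{\pm1\}^\Gamma$.
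\end{itemize}
Its sources and targets are
\begin{align*}
S_\tau&=\{(i,w_i,x'\circ\sigma_{e_i}):\ i\in[k],\
   x'\text{ agrees with }x\text{ on }J\times\{1,2\}\},\\
T_\tau&=\{(i,w_i,x'\circ\sigma_{e_i}):\ i\in[k],\
   x'\text{ agrees with }{-x}\text{ on }J\times\{1,2\}\}.
\end{align*}
These sets are disjoint, and each has $k\,2^{2r-2|J|}$ elements. There are
polynomially many basic tests. Since the game is regular and $x$ is uniform,
a random source of a random basic test is uniform on $V_0$, and so is a random
target.

\begin{claim}\label{claim:complete}
If $\varphi$ is satisfiable, then some coloring $f_0$ of $V_0$ splits at least
a $b^{-\delta}$ fraction of the basic tests.
\end{claim}

\begin{proof}
Let $\ell$ satisfy at least a $1-\zeta$ fraction of the edges, and put
$f_0(i,w,y)=y_{\ell(w)}$. A test is split whenever $\ell$ satisfies all $k$ of
its edges, $\ell(u)\in J$, and $x_{(\ell(u),1)}=x_{(\ell(u),2)}$. This happens
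with probability at least
$(1-k\zeta)\rho^4/2\ge\rho^5=b^{-50/p}\ge b^{-\delta}$.
\end{proof}

\medskip
\noindent{\bf The excess.}\quad
For $g:V_0\to[0,\infty)$, define the {\em excess} of $g$ on a basic test
$\tau$ by
\[
(\Phi g)(\tau)=\bigl(S_\tau[g]-2\,T_\tau[g]\bigr)_+ .
\]
To bound it we need a lemma about a single cube. For $\beta\subseteq\Gamma$,
let $\bar\beta\subseteq[r]$ be the projection of $\beta$ to the first
coordinate. For $h:\{\pm1\}^\Gamma\to\mathbb{R}$, let $h_J(x)$ be the average
of $h$ over the vectors that agree with $x$ on $J\times\{1,2\}$. For
$j\in[r]$, put
\[
\Inf_j(h)=\sum_{\beta:\ j\in\bar\beta}2^{-|\bar\beta|}\,\hat h(\beta)^2 .
\]
Let $\Inf(h)\in\mathbb{R}^r$ be the vector of these influences, and
$|\Inf(h)|$ its Euclidean length. Note that
$|\Inf(h)|\le\sum_j\Inf_j(h)\le\|h\|_2^2$. The following lemma is proved in
the appendix.

\begin{lemma}\label{lem:key}
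Let $h:\{\pm1\}^\Gamma\to[0,\infty)$. For a random $J\subseteq[r]$ of size
$\rho^4r$ and a random $x\in\{\pm1\}^\Gamma$,
\[
\E_{J,x}\bigl(h_J(x)-2h_J(-x)\bigr)_+^2
\le\rho^{p/4}\,\|h\|_2^2+\frac1\rho\,|\Inf(h)| .
\]
\end{lemma}

We bound the excess of a whole family of functions at once. This is the form
that survives taking products.

\begin{claim}\label{claim:sound}
Suppose that $\varphi$ is unsatisfiable. Let $(g_\omega)_{\omega\in\Omega}$ be
a finite family of nonnegative functions on $V_0$ such that
$\sum_\omega\|g_\omega(i,w,\cdot)\|_2^2\le1$ for every table $(i,w)$. Then
\[
\sum_\omega\E_\tau\,(\Phi g_\omega)(\tau)^2\le b^{-2}.
\]
\end{claim}

\begin{proof}
Fix $u$ and $e_1,\ldots,e_k$. Put
$h_{\omega,i}(x)=g_\omega(i,w_i,x\circ\sigma_{e_i})$ and
$h_\omega=\frac1k\sum_ih_{\omega,i}$. Then
$S_\tau[g_\omega]=(h_\omega)_J(x)$ and $T_\tau[g_\omega]=(h_\omega)_J(-x)$. By
convexity, $\sum_\omega\|h_\omega\|_2^2\le1$. So Lemma~\ref{lem:key} gives
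\begin{equation}\label{eq:afterlemma}
\sum_\omega\E_\tau\,(\Phi g_\omega)(\tau)^2
\le\rho^{p/4}+\frac1\rho\E_{u,e_1,\ldots,e_k}\ \sum_\omega|\Inf(h_\omega)| .
\end{equation}
Each $\sqrt{\Inf_j}$ is a seminorm, so $\Inf_j(h_\omega)\le
k^{-2}\sum_{i,i'}\sqrt{\Inf_j(h_{\omega,i})\,\Inf_j(h_{\omega,i'})}$. The
triangle inequality in $\mathbb{R}^r$ then gives
\begin{equation}\label{eq:pairs}
\sum_\omega|\Inf(h_\omega)|\le\frac1{k^2}\sum_{i,i'}P_{i,i'},
\qquad\text{where}\quad
P_{i,i'}=\sum_\omega
\bigl\langle\Inf(h_{\omega,i}),\Inf(h_{\omega,i'})\bigr\rangle^{1/2}.
\end{equation}
We have $P_{i,i}\le\sum_\omega\|h_{\omega,i}\|_2^2\le1$. We will show that
$\E P_{i,i'}\le2\sqrt\zeta$ for $i\ne i'$.

For a table $(i,w)$, an index $\omega$, and a label $a\in[2r]$, write
$g=g_\omega(i,w,\cdot)$ and define
\[
\lambda_{i,w}(\omega,a)=\sum_{\beta\ni a}\frac{\hat g(\beta)^2}{|\beta|},
\qquad
\lambda_{i,w}(\omega)=\sum_a\lambda_{i,w}(\omega,a).
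\]
By hypothesis, $\sum_\omega\lambda_{i,w}(\omega)\le1$. Every nonempty
$\beta\subseteq[2r]$ and every edge $e$ satisfy
$|\beta|\le2|\pi_e(\beta)|\le2^{|\pi_e(\beta)|}$. Hence
\begin{equation}\label{eq:decode}
\Inf_j(h_{\omega,i})\le\sum_{a:\ \pi_{e_i}(a)=j}\lambda_{i,w_i}(\omega,a).
\end{equation}

We label all tables by correlated sampling. Draw one infinite sequence of
independent uniform pairs $(\omega,z)\in\Omega\times[0,1]$. The table $(i,w)$
stops at the first pair with $z<\lambda_{i,w}(\omega)$. It then takes the
label $a$ with probability $\lambda_{i,w}(\omega,a)/\lambda_{i,w}(\omega)$,
independently of the other tables. If $\lambda_{i,w}$ vanishes identically,
the table takes an arbitrary label.

Let $i\ne i'$, and write $\lambda=\lambda_{i,w_i}$ and
$\lambda'=\lambda_{i',w_{i'}}$. Say that the tables $(i,w_i)$ and
$(i',w_{i'})$ {\em agree} if their labels have the same image under
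$\pi_{e_i}$ and $\pi_{e_{i'}}$, respectively. Let $\psi$ be the probability
that they agree. Let $\psi_\omega$ be that probability given that both stop at
the same pair and that this pair has index $\omega$ (and $\psi_\omega=0$ if
this cannot happen). The event conditioned on has probability at least
$\frac12\min\{\lambda(\omega),\lambda'(\omega)\}$, because
$\sum_\omega\max\{\lambda(\omega),\lambda'(\omega)\}\le2$.
By~\eqref{eq:decode} and the Cauchy--Schwarz inequality,
\[
P_{i,i'}\le\sum_\omega\sqrt{\lambda(\omega)\lambda'(\omega)\psi_\omega}
\le\Bigl(2\sum_\omega\min\{\lambda(\omega),\lambda'(\omega)\}\,
\psi_\omega\Bigr)^{1/2}\le2\sqrt\psi .
\]

Now label the game. Give each $w\in W$ the label of the table $(i,w)$. For
each $u\in U$, pick a random edge $e'=(u,w')$, and give $u$ the image under
$\pi_{e'}$ of the label of the table $(i',w')$. The expected fraction of
satisfied edges is $\E_{u,e_i,e_{i'}}\psi$, which is therefore at most
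$\zeta$. By concavity, $\E P_{i,i'}\le2\sqrt\zeta=1/k$.

Thus the expectation of~\eqref{eq:pairs} is at most $2/k$, and the right side
of~\eqref{eq:afterlemma} is at most
$\rho^{p/4}+2/(k\rho)=3\rho^{p/4}\le\rho^{p/5}=b^{-2}$.
\end{proof}

\medskip
\noindent{\bf The product.}\quad
Let $V=V_0^t$. For each sequence $(\tau_1,\ldots,\tau_t)$ of basic tests, with
sources $S_l$ and targets $T_l$, the list $\LL$ contains the test $(S,T)$
given by
\[
S=S_1\times\cdots\times S_t,\qquad T=\bigcup_{l=1}^tT^{(l)},\qquad
T^{(l)}=S_1\times\cdots\times S_{l-1}\times T_l\times S_{l+1}\times\cdots
\times S_t .
\]
The sets $S,T^{(1)},\ldots,T^{(t)}$ are pairwise disjoint and have the same
size. A random target of a random test is uniform on $V$. The ratio
$|V|/|T|=(|W|\,2^{2\rho^4r})^t/t$ is an integer, because $t$ is a power of
two. So $(V,\LL)$ is a test system, and it can be constructed in time
$N^{O(t)}$.

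If $\varphi$ is satisfiable, put $f(v_1,\ldots,v_t)=\prod_lf_0(v_l)$, with
$f_0$ from Claim~\ref{claim:complete}. This coloring splits $(S,T)$ whenever
$f_0$ splits every $\tau_l$. That happens with probability at least
$b^{-\delta t}=m^{-\delta}$, which proves part~(i).

Now suppose that $\varphi$ is unsatisfiable, and let $A\subseteq V$. Let $G_0$
be the indicator function of $A$. We apply $\Phi$ to one coordinate after
another, defining
\[
G_l(\tau_1,\ldots,\tau_l,v_{l+1},\ldots,v_t)=
\bigl(\Phi\,G_{l-1}(\tau_1,\ldots,\tau_{l-1},\,\cdot\,,v_{l+1},\ldots,v_t)
\bigr)(\tau_l).
\]

\begin{claim}\label{claim:tensor}
$\E\,G_t(\tau_1,\ldots,\tau_t)^2\le b^{-2t}$.
\end{claim}

\begin{proof}
Write each $v_j$ as a table together with a vector $y_j$. We show by induction
on $l$ that, for every fixed choice of the tables in coordinates
$l+1,\ldots,t$, the average of $G_l^2$ over
$\tau_1,\ldots,\tau_l,y_{l+1},\ldots,y_t$ is at most $b^{-2l}$. This is clear
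for $l=0$.

For $l\ge1$, fix the tables in coordinates $l+1,\ldots,t$. Let $\Omega$ be the
set of all tuples $\omega=(\tau_1,\ldots,\tau_{l-1},y_{l+1},\ldots,y_t)$. Let
$g_\omega$ be the function of $v_l$ obtained from $G_{l-1}$ by fixing
$\omega$, multiplied by $b^{l-1}|\Omega|^{-1/2}$. The induction hypothesis
holds for every table in coordinate $l$, so this family satisfies the
assumption of Claim~\ref{claim:sound}. Since $\Phi$ commutes with
multiplication by positive constants, that claim gives the bound $b^{-2l}$.
\end{proof}

\begin{claim}\label{claim:hybrid}
Every test of $\LL$ satisfies
$S[A]\le2t\cdot T[A]+G_t(\tau_1,\ldots,\tau_t)$.
\end{claim}

\begin{proof}
Let $Q_l$ be the average of $G_l(\tau_1,\ldots,\tau_l,\cdot)$ over
$S_{l+1}\times\cdots\times S_t$. Then $Q_0=S[A]$ and
$Q_t=G_t(\tau_1,\ldots,\tau_t)$. The inequality
$S_l[g]\le2T_l[g]+(\Phi g)(\tau_l)$ shows that $Q_{l-1}-Q_l$ is at most twice
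the average of $G_{l-1}(\tau_1,\ldots,\tau_{l-1},\cdot)$ over
$T_l\times S_{l+1}\times\cdots\times S_t$.

For $g\ge0$ we have $(\Phi g)(\tau)\le S_\tau[g]$. By induction, $G_{l-1}$ is
therefore at most the average of $G_0$ over $S_1\times\cdots\times S_{l-1}$ in
its first $l-1$ coordinates. Hence $Q_{l-1}-Q_l\le2T^{(l)}[A]$. Summing over
$l$ proves the claim, since $\sum_lT^{(l)}[A]=t\cdot T[A]$.
\end{proof}

Claims~\ref{claim:tensor} and~\ref{claim:hybrid} give
\[
\E_{(S,T)\in\LL}\bigl(S[A]-2t\cdot T[A]\bigr)_+\le\E G_t
\le\bigl(\E G_t^2\bigr)^{1/2}\le b^{-t}=\frac1m .
\]
This proves part (ii), and with it Theorem~\ref{thm:structure}.

\section{Conclusion}

In three dimensions, Mitchell's planar algorithm followed by one round of
divide and conquer achieves the best possible exponent of $\log n$, unless NP
has randomized quasipolynomial-time algorithms.

Our result determines the exponent, but not the lower-order factors. Is MISB
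hard to approximate within $\log n/(\log\log n)^{O(1)}$? Can the reduction be
made deterministic for unweighted boxes? Finally, Theorem~\ref{thm:main}
applies in every dimension $d\ge3$, but it matches the upper bound
$O(\log^{d-2}n)$ only for $d=3$. Is $d-2$ the correct exponent for $d\ge4$?

\appendix
\section*{Appendix}
\subsection*{Proof of Lemma~\ref{lem:key}}

\begin{proof}
Both sides are homogeneous of degree $2$ in $h$, so assume that $\|h\|_2=1$.
Let $\mu=\E h\in(0,1]$, and define
\[
Z_J=\sum_{\beta\ne\emptyset:\ \bar\beta\subseteq J}
p^{2|\bar\beta|}\,\hat h(\beta)^2,
\qquad
X_J=\E_x\bigl(h_J(x)-2h_J(-x)\bigr)_+^2 .
\]
The Fourier expansion of $h_J$ consists of the terms of $h$ with
$\bar\beta\subseteq J$. Since $|\beta|\le2|\bar\beta|$, the first inequality
of~\eqref{eq:hyper} gives $\|h_J-\mu\|_p^2\le Z_J$. Since $h_J\ge0$, we also
have
\begin{equation}\label{eq:crude}
X_J\le\|h_J\|_2^2\le\mu^2+Z_J .
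\end{equation}

\smallskip
\noindent{\em The mean of $Z_J$.}
We have $\Pr[\bar\beta\subseteq J]\le\rho^{4|\bar\beta|}$.
By~\eqref{eq:rho}, every $\beta\ne\emptyset$ satisfies
$(p^2\rho^4)^{|\bar\beta|}\le\rho^{3|\bar\beta|}\le\rho\cdot\rho^{|\beta|}$.
So the second inequality of~\eqref{eq:hyper} gives
$\E Z_J\le\rho\|h\|_{1+\rho}^2$. By H\"older's inequality,
$\E h^{1+\rho}\le(\E h)^{1-\rho}(\E h^2)^\rho=\mu^{1-\rho}$. Hence
\begin{equation}\label{eq:mean}
\E Z_J\le\rho\,\mu^{2(1-\rho)/(1+\rho)}\le\rho\,\mu^{2-4\rho}.
\end{equation}

\smallskip
\noindent{\em The variance of $Z_J$.}
Consider the events $\bar\beta\subseteq J$ and $\bar\gamma\subseteq J$. If
$\bar\beta$ and $\bar\gamma$ are disjoint, their covariance is at most $0$,
because $J$ is a uniformly random set of fixed size. Otherwise it is at most
$\rho^{4|\bar\beta\cup\bar\gamma|}\le\rho^{2|\bar\beta|+2|\bar\gamma|}$. Since
$(p\rho)^2\le1/2$, we get
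\begin{equation}\label{eq:var}
\mathrm{Var}\,Z_J\le
\sum_{\beta,\gamma:\ \bar\beta\cap\bar\gamma\ne\emptyset}
2^{-|\bar\beta|-|\bar\gamma|}\,\hat h(\beta)^2\hat h(\gamma)^2
\le\sum_j\Inf_j(h)^2=|\Inf(h)|^2 .
\end{equation}

\smallskip
We now distinguish cases.
\begin{description}
\item[(1)] [$\mu\le\rho^p$] By \eqref{eq:crude} and~\eqref{eq:mean},
$\E X_J\le\mu^2+\rho\mu^{2-4\rho}\le2\mu\le\rho^{p/4}$.

\item[(2)] [$\mu>\rho^p$] Now $\mu^{-4\rho}\le2$ by~\eqref{eq:rho}, so
$\E Z_J\le2\rho\mu^2$. We bound $X_J$ separately for each $J$.
\begin{description}
\item[(a)] [$Z_J\le4\rho\mu^2$] Let
$\Delta(x)=|h_J(x)-\mu|+2|h_J(-x)-\mu|$. Then
$h_J(x)-2h_J(-x)\le\Delta(x)-\mu$, and
$\|\Delta\|_p\le3\sqrt{Z_J}\le6\sqrt\rho\,\mu$. Since
$(\Delta-\mu)_+^2\le\Delta^p/\mu^{p-2}$, we obtain
$X_J\le(36\rho)^{p/2}\mu^2\le\rho^{p/4}$.
\item[(b)] [$Z_J>4\rho\mu^2$] By~\eqref{eq:crude},
$X_J\le\bigl(\frac1{4\rho}+1\bigr)Z_J\le Z_J/(2\rho)$. Also $Z_J$ is at least
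twice its mean, so $X_J\le|Z_J-\E Z_J|/\rho$.
\end{description}
Averaging over $J$ and using~\eqref{eq:var}, we get
$\E X_J\le\rho^{p/4}+|\Inf(h)|/\rho$.
\end{description}
In both cases the stated bound holds.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AHW} A.~Adamaszek, S.~Har-Peled, and A.~Wiese. Approximation schemes
for independent set and sparse subsets of polygons. {\em J. ACM},
66(4):29, 2019.

\bibitem{AKS} P.~K. Agarwal, M.~van Kreveld, and S.~Suri. Label placement by
maximum independent set in rectangles. {\em Comput. Geom.}, 11:209--218, 1998.

\bibitem{BK} N.~Bansal and S.~Khot. Optimal long code test with one free bit.
In {\em Proc. FOCS}, 2009.

\bibitem{BKS} B.~Barak, P.~K. Kothari, and D.~Steurer. Small-set expansion in
shortcode graph and the 2-to-2 conjecture. In {\em Proc. ITCS}, 2019.

\bibitem{BDMR} P.~Berman, B.~DasGupta, S.~Muthukrishnan, and S.~Ramaswami.
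Improved approximation algorithms for rectangle tiling and packing. In {\em
Proc. SODA}, 2001.

\bibitem{Burling} J.~P. Burling. {\em On Coloring Problems of Families of
Polytopes}. PhD thesis, University of Colorado, 1965.

\bibitem{MPT} D.~Catanzaro, S.~Chaplick, S.~Felsner, B.~V. Halld\'orsson,
M.~M. Halld\'orsson, T.~Hixon, and J.~Stacho. Max point-tolerance graphs. {\em
Discrete Appl. Math.}, 216:84--97, 2017.

\bibitem{CC09} P.~Chalermsook and J.~Chuzhoy. Maximum independent set of
rectangles. In {\em Proc. SODA}, 2009.

\bibitem{CW} P.~Chalermsook and B.~Walczak. Coloring and maximum weight
independent set of rectangles. In {\em Proc. SODA}, 2021.

\bibitem{Chlebik} M.~Chleb\'{\i}k and J.~Chleb\'{\i}kov\'a. The complexity of
combinatorial optimization problems on $d$-dimensional boxes. {\em SIAM J.
Discrete Math.}, 21(1):158--169, 2007.

\bibitem{DKKMSa} I.~Dinur, S.~Khot, G.~Kindler, D.~Minzer, and M.~Safra.
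Towards a proof of the 2-to-1 games conjecture? In {\em Proc. STOC}, 2018.

\bibitem{DKKMSb} I.~Dinur, S.~Khot, G.~Kindler, D.~Minzer, and M.~Safra. On
non-optimally expanding sets in Grassmann graphs. In {\em Proc. STOC}, 2018.

\bibitem{DS} I.~Dinur and D.~Steurer. Analytical approach to parallel
repetition. In {\em Proc. STOC}, 2014.

\bibitem{EJS} T.~Erlebach, K.~Jansen, and E.~Seidel. Polynomial-time
approximation schemes for geometric intersection graphs. {\em SIAM J.
Comput.}, 34:1302--1323, 2005.

\bibitem{GRR} R.~Gajjala, R.~Raman, and S.~Ray. Guillotine cuts for rectangle
packings and independent sets. arXiv:2612.06102, 2026.

\bibitem{Galvez} W.~G\'alvez, A.~Khan, M.~Mari, T.~M\"omke, M.~R. Pittu, and
A.~Wiese. A $(2+\eps)$-approximation algorithm for maximum independent set of
rectangles. arXiv:2106.00623, 2021.

\bibitem{KMS17} S.~Khot, D.~Minzer, and M.~Safra. On independent sets, 2-to-2
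games, and Grassmann graphs. In {\em Proc. STOC}, 2017.

\bibitem{KMS23} S.~Khot, D.~Minzer, and M.~Safra. Pseudorandom sets in
Grassmann graph have near-perfect expansion. {\em Ann. of Math.},
198(1):1--92, 2023.

\bibitem{KW} T.~Krawczyk and B.~Walczak. On-line approach to off-line coloring
problems on graphs with geometric representations. {\em Combinatorica},
37:1139--1179, 2017.

\bibitem{Mitchell} J.~S.~B. Mitchell. Approximating maximum independent set
for rectangles in the plane. In {\em Proc. FOCS}, 2021. arXiv:2101.00326.

\bibitem{MOO} E.~Mossel, R.~O'Donnell, and K.~Oleszkiewicz. Noise stability of
functions with low influences: invariance and optimality. {\em Ann. of Math.},
171(1):295--341, 2010.

\bibitem{ODonnell} R.~O'Donnell. {\em Analysis of Boolean Functions}.
Cambridge University Press, 2014.

\bibitem{Tomon23} I.~Tomon. Lower bounds for piercing and coloring boxes.
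arXiv:2209.09887, 2022.

\bibitem{Tomon26} I.~Tomon. Geometric triangle-free graphs of large chromatic
number. arXiv:2610.03517, 2026.

\bibitem{Zuckerman} D.~Zuckerman. Linear degree extractors and the
inapproximability of max clique and chromatic number. {\em Theory Comput.},
3:103--128, 2007.

\end{thebibliography}

\end{document}
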